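# R-equivalence on geometrically rational varieties over Laurent series fields

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Sections of retract rational fibrations
3. Chains of rational curves in the special fiber
4. Integral models of the line
5. Filling the holes

References

## 1. Introduction

a. The problem
b. The result and the method
c. Questions left open
d. Plan of the paper and sources

**a. The problem.**

The main result of this paper is theorem 1.5. I first recall the equivalence relation it concerns, and what is known about that relation.

**1.1 Definition** (Manin). Let $X$ be a projective variety over a field $K$. *R-equivalence* is the equivalence relation on $X(K)$ generated by $f(0)\sim f(\infty)$, for all $K$-morphisms $f:\mathbb P^1_K\to X$.

**1.2 Conventions.** Throughout, $k$ is an algebraically closed field of characteristic zero, $\mathcal O=k[[t]]$ and $K=k((t))$. The finite extensions of $K$ are the fields $K_N=k((t^{1/N}))$. Varieties are geometrically integral, and $X$ has dimension $n\ge 1$.

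A smooth projective rationally connected variety over $K$ has a rational point, as a consequence of [GHS]. The next question is raised by Colliot-Thélène in [CT], §10.

**1.3 Problem.** Let $X$ be a smooth projective rationally connected variety over $K=k((t))$. Are all points of $X(K)$ R-equivalent?

Kollár [Ko] proved that the answer is yes if $X$ has good reduction. With bad reduction, it is known for several special classes:

**1.3.1** Compactifications of tori [CTSa], and conic bundle surfaces of degree at least 4 [CTSk].

**1.3.2** Cubic hypersurfaces of dimension at least 4 [Ma], and complete intersections of very low degree [Pi].

**1.3.3** Del Pezzo surfaces of degree 4, and those cubic surfaces which acquire a GIT stable reduction after base change [T1].

To my knowledge, 1.3 has been open already for surfaces, in particular for Del Pezzo surfaces of degree 1 and 2 and for conic bundles with many singular fibers. The analogous question for rational equivalence of zero-cycles is treated in [T2] and [IH], §5. That question is weaker, since curves of any genus may be used.

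**b. The result and the method.**

**1.4 Definition.** A variety $X$ over a field $F$ is *retract rational* if there are nonempty open sets $V\subset X$ and $V'\subset\mathbb A^M_F$, and morphisms
$$\iota:V\to V',\qquad \rho:V'\to X,$$
such that $\rho\iota$ is the inclusion. It is *geometrically retract rational* if this holds over $\overline F$.

Rational and stably rational varieties are retract rational, and retract rational varieties are rationally connected. If $X$ is smooth, then $\rho$ is smooth along $\iota(V)$.

**1.5 Theorem.** *Let $X$ be a smooth projective geometrically retract rational variety over $K=k((t))$, and let $x,x'\in X(K)$. There is a $K$-morphism $f:\mathbb P^1_K\to X$ with $f(\infty)=x$ and $f(0)=x'$.*

Thus 1.3 has a positive answer for all geometrically rational varieties. Nothing is assumed about the dimension, the reduction or the Galois action. Rationally connected surfaces are geometrically rational, so we obtain:

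**1.6 Corollary.** *Problem 1.3 has a positive answer in dimension 2. In particular, R-equivalence is trivial on every smooth Del Pezzo surface over $K$, and on every smooth conic bundle surface over $\mathbb P^1_K$.*

**1.7 Remark.** The parametrization $\rho$ exists only over some $K_N$, whereas the curve has to be defined over $K$. I deal with this in two stages.

First I join $x$ to $x'$ by an analytic map, defined over $K$, from $\mathbb P^1$ minus finitely many open discs. A substitution $z\mapsto z^{N'}$ keeps the points $0$ and $\infty$ rational, while it forces the field of definition of each missing disc to contain $K_N$. The discs can then be filled in using $\rho$.

**c. Questions left open.**

**1.8** I do not settle 1.3 for all rationally connected varieties. Retract rationality is used twice, in 2.1 and in 5.1, each time to extend a map across a disc after a small perturbation. Is 5.1 true for every smooth projective rationally connected variety?

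**1.9** Can the degree of $f$ in 1.5 be bounded in terms of the dimension and the degree of $X$? The proof gives no such bound.

**d. Plan of the paper and sources.**

§2 contains a gluing lemma, and uses it to prove the case of the weak approximation conjecture of Hassett and Tschinkel [HT] that I need. The method is Runge approximation with poles, as in [Go], [BW] and [AF]. This step is auxiliary, and I claim no priority for it. Roth and Starr [RS] showed that triviality of R-equivalence over Laurent series fields implies weak approximation. The argument here runs in the opposite direction.

In §3, I let a suitable section degenerate into the special fiber of a normal crossings model of $X$. The limit contains a chain of rational curves of a particular kind, which I call links. They play the role of the equivariant rational curves that Tian and Zong [TZ] use for isotrivial families.

In §4 the chain is lifted to a map from an affinoid subdomain of $\mathbb P^1_K$. The lifting is an explicit form of the infinitesimal lifting property of log smooth morphisms [Ka].

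In §5, I fill the holes and conclude. The rings used there are those of field patching [HH]. The use of a rational parametrization follows the factorization theorems for rational and retract rational groups in [HHK] and [Kr].

## 2. Sections of retract rational fibrations

The aim of this section is 2.1. Lemma 2.2 is stated over any complete valued field, because it is applied here over $\mathbb C$ and in §5 over $K$.

**2.1 Proposition.** *Let $\Omega$ be an algebraically closed field of characteristic zero. Let $X$ be a smooth projective geometrically retract rational variety over $\Omega(s)$, with a projective model $\pi:\mathcal X\to\mathbb P^1_\Omega$. Let $S\subset\mathbb P^1(\Omega)$ be finite. For $p\in S$, let $x_p$ be a point of $X$ over the completion of $\Omega(s)$ at $p$.*

*Then $\pi$ has a section whose value at each $p\in S$ is the specialization of $x_p$.*

**2.2 Lemma.** *Let $\mathcal E$ be a commutative Banach algebra over a complete, nontrivially valued field. Assume that $\mathcal E=\mathcal E^-\oplus\mathcal E^+$ is a direct sum of closed subspaces, and let $\mathcal M\subset\mathcal E$ be a subring containing $\mathcal E^+$. Let*
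$$\Psi(h)=\Psi_0+Jh+Q(h)$$
*be a map from a neighborhood of $0$ in $(\mathcal E^-)^M$ to $\mathcal E^M$. Assume:*

*2.2.1 $J\in GL_M(\mathcal E)$, and the entries of $\Psi_0$ and $J$ lie in the closure of $\mathcal M$.*

*2.2.2 $Q(0)=0$, and $\|Q(h)-Q(h')\|\le C\max(\|h\|,\|h'\|)\,\|h-h'\|$ for a constant $C$.*

*Then there are arbitrarily small $h\in(\mathcal E^-)^M$ with $\Psi(h)\in\mathcal M^M$.*

*Proof.* Let $\Pi$ be the projection onto $(\mathcal E^-)^M$; it is bounded. Choose, in this order, a matrix $J'\in GL_M(\mathcal E)$ with entries in $\mathcal M$, an arbitrarily small $\epsilon>0$, and $\Psi_0'\in\mathcal M^M$, so that
$$\|\Pi\|\,\|J'^{-1}J-1\|\le\tfrac14,\qquad \|\Pi\|\,\|J'^{-1}\|\,C\epsilon\le\tfrac14,\qquad \|\Pi\|\,\|J'^{-1}(\Psi_0-\Psi_0')\|\le\tfrac\epsilon2.$$
Consider the map
$$h\longmapsto h-\Pi J'^{-1}(\Psi(h)-\Psi_0')=-\Pi\Bigl(J'^{-1}(\Psi_0-\Psi_0')+(J'^{-1}J-1)h+J'^{-1}Q(h)\Bigr).$$
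On the closed ball of radius $\epsilon$ it has Lipschitz constant at most $1/2$, and it sends this ball to itself. At its fixed point, $J'^{-1}(\Psi(h)-\Psi_0')\in(\mathcal E^+)^M$. Hence $\Psi(h)\in\Psi_0'+J'(\mathcal E^+)^M\subset\mathcal M^M$. ∎

**2.3 Proof of 2.1.**

**2.3.1** *Reductions.* After resolving singularities, $\mathcal X$ is smooth. The specialization $z_p$ of $x_p$ is then a point where $\pi$ is smooth, and we want a section through the points $z_p$.

The model, these points and the maps in 1.4 are defined over a countable algebraically closed field. The sections through the $z_p$ form a scheme locally of finite type over that field. We may therefore take $\Omega=\mathbb C$.

The maps $\iota,\rho$ are defined over a finite extension of $\mathbb C(s)$, and we may shrink $V$ so that it comes from an open subset of $X$. By [GHS], every fiber of $\pi$ contains a point where $\pi$ is smooth, so we are free to enlarge $S$. We may thus assume that, over $\mathbb P^1\setminus S$, the map $\pi$ is smooth with connected fibers, and that we have:

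- a finite étale cover $B\to\mathbb P^1\setminus S$;
- dense open sets $\mathcal V\subset\pi^{-1}(\mathbb P^1\setminus S)$ and $\mathcal V'\subset B\times\mathbb A^M$;
- $B$-morphisms $\iota:\mathcal V_B\to\mathcal V'$ and $\rho:\mathcal V'\to\mathcal X_B$ whose composite is the inclusion.

Choose a local holomorphic section $\sigma_p$ through $z_p$ which meets $\mathcal V$. Blow up the points $z_p$, and lift the $\sigma_p$. Near the new point $\sigma_p(p)$, the fiber coincides with the exceptional divisor. It is now enough to find a global section whose value at each $p\in S$ is *close* to $\sigma_p(p)$.

**2.3.2** *A section over a disc containing $S$.* Take small disjoint closed discs about the points of $S$. Join them by disjoint smooth arcs, transversal to their boundaries, to form a contractible compact set $E$. The fibers over the arcs are connected, so the $\sigma_p$ extend to a smooth section over $E$.

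Mergelyan's theorem for manifold-valued maps ([FFW], §7) says that a smooth map from such a set to a complex manifold, holomorphic near the discs, is a $C^1$ limit of maps holomorphic near $E$. Let $f$ be a close approximation of our section.

Then $\pi f$ is $C^1$-close to the identity on $E$, so it is biholomorphic near $E$. The map $\sigma=f\circ(\pi f)^{-1}$ is a holomorphic section near $\pi f(E)$. It meets $\mathcal V$, and $\sigma(p)$ is close to $\sigma_p(p)$ for $p\in S$.

Choose a closed topological disc $A$ with smooth boundary $\gamma$, containing $\pi f(E)$ in its interior, such that $\sigma$ is holomorphic near $A$. Let $D$ be the complementary closed disc. It avoids $S$, so $B$ splits near $D$. Fix one sheet, and regard $\iota$ and $\rho$ as defined over a neighborhood of $D$.

**2.3.3** *Coordinates along $\gamma$.* For a general linear map $\lambda:\mathbb C^M\to\mathbb C^{M-n}$, the map $\Theta=(\rho,\lambda)$ is étale at $\iota\sigma(s)$ for some $s\in\gamma$. The points $s$ near $\gamma$ where $\sigma(s)\notin\mathcal V$, or where $\Theta$ is not étale at $\iota\sigma(s)$, then form a discrete set. Move $\gamma$ slightly to avoid them. Since $\Theta$ preserves $s$, it is biholomorphic near $\iota\sigma(\gamma)$.

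The image of $\sigma$ has a Stein neighborhood [Si], on which we may assume that $\pi$ is smooth. Extend a frame of $\sigma^*T_{\mathcal X/\mathbb P^1}$ near $A$ to vertical vector fields, and compose their flows. This gives a holomorphic map $\Phi(s,h')\in\pi^{-1}(s)$, defined near $A\times\{0\}\subset\mathbb P^1\times\mathbb C^n$. It satisfies $\Phi(s,0)=\sigma(s)$, and its derivative in $h'$ is invertible.

For $h=(h',h'')\in\mathbb C^n\times\mathbb C^{M-n}$, let $\Psi(s,h)\in\mathbb C^M$ be the coordinates of
$$\Theta^{-1}\bigl(\Phi(s,h'),\ \lambda\iota\sigma(s)+h''\bigr).$$
This is holomorphic near $\gamma\times\{0\}$, with invertible derivative in $h$.

**2.3.4** *Gluing.* Let $\mathcal E$ be the algebra of Hölder functions of exponent $1/2$ on $\gamma$. Let $\mathcal E^+$ consist of those which extend holomorphically to the interior of $D$. Let $\mathcal E^-$ consist of those which extend holomorphically to the interior of $A$ and vanish at a fixed interior point. The Cauchy integral gives $\mathcal E=\mathcal E^-\oplus\mathcal E^+$. Let $\mathcal M$ be the ring generated by $\mathcal E^+$ and the rational functions without poles on $\gamma$.

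Apply 2.2 to $h\mapsto\Psi(s,h(s))$. Condition 2.2.1 holds by Runge's theorem, and 2.2.2 follows from the Taylor expansion in $h$. We obtain $h$, holomorphic inside $A$ and uniformly small on $A$, such that $\Psi(s,h(s))$ extends to a meromorphic map $\psi$ inside $D$.

Since $\rho$ is algebraic and $\mathcal X$ is projective, $\rho(s,\psi(s))$ extends to a holomorphic section inside $D$. It agrees on $\gamma$ with the section $\Phi(s,h'(s))$ over $A$. By Morera's theorem the two form a holomorphic section over $\mathbb P^1$. This section is algebraic, and it is close to $\sigma$ at the points of $S$. ∎

## 3. Chains of rational curves in the special fiber

From now on $X,x,x'$ are as in 1.5. I define links in 3.2, and show in 3.3 that the specializations of $x$ and $x'$ are joined by a chain of them.

**3.1 Notation.** By resolution of singularities, $X$ has a regular projective model $\mathcal X$ over $\mathcal O$ whose special fiber
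$$Y=\sum_{i=1}^{\mu} m_iY_i$$
has simple normal crossings support. Fix a common multiple $m\ge2$ of the $m_i$. For a point $p\in Y$, closed or not, put
$$I(p)=\{i\mid p\in Y_i\},\qquad d(p)=\gcd\{m_i\mid i\in I(p)\}.$$
In the local ring of $\mathcal X$ at $p$ we can write $t=u\,\theta^{d(p)}$ with $u$ a unit. The residue $u(p)$ is well defined up to $d(p)$-th powers.

A $K$-point of $X$ specializes to a point lying on a single $Y_i$, and this component has $m_i=1$.

**3.2 Definition.** Let $q:\mathbb P^1_k\to Y$ be a morphism, possibly constant. Let $s$ be the coordinate on $\mathbb P^1_k$, and $p$ the image of the generic point. I call $q$ a *link* from $q(0)$ to $q(\infty)$ if
$$q^*u(p)\in s\cdot\bigl(k(s)^\times\bigr)^{d(p)}.$$

**3.3 Proposition.** *There are points $P_0,\dots,P_l\in Y(k)$, with $l\ge1$, and links $q_j$ from $P_{j-1}$ to $P_j$, such that $P_0$ and $P_l$ are the specializations of $x$ and $x'$.*

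**3.4 Proof of 3.3.**

**3.4.1** *We may assume that $\mathcal X$ is defined over the henselization $\mathcal O^h$ of $k[t]_{(t)}$.*

Choose $N$ such that $X$ is retract rational over $K_N$. The model descends to a flat projective scheme over a finitely generated $\mathcal O^h$-algebra $R\subset\mathcal O$. After enlarging $R$, this scheme is smooth over $R[1/t]$ with geometrically integral fibers. We may also assume that the data of 1.4 are defined over $R[1/t,t^{1/N}]$, with $V$ meeting every fiber.

By Greenberg's approximation theorem [Gr], there is an $\mathcal O^h$-homomorphism $R\to\mathcal O^h$ congruent to the inclusion modulo $t^2$. It gives a flat projective scheme $\mathcal X'$ with smooth geometrically retract rational generic fiber, and with $\mathcal X'\equiv\mathcal X$ modulo $t^2$.

At points of $Y$ the two schemes have the same cotangent spaces and dimensions. So $\mathcal X'$ is regular, with the same normal crossings fiber. If $t=u\theta^d$ on $\mathcal X$, then lifts of $u,\theta$ to $\mathcal X'$ satisfy $u'\theta'^d=t(1+tf)$ for some regular function $f$. Hence $\mathcal X$ and $\mathcal X'$ have the same links.

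Finally, the specializations of $x$ and $x'$ lift to $\mathcal O$-points of $\mathcal X'$ by Hensel's lemma. We may therefore replace $\mathcal X$ by $\mathcal X'_{\mathcal O}$.

**3.4.2** *A family over the $t$-line.* Now $X$ comes from a variety $X_F$ over a finite extension $F\subset K$ of $k(t)$. Let $X^\natural$ be the Weil restriction of $X_F$ to $k(t)$. It is smooth and projective. Geometrically it is a product of retract rational varieties, hence retract rational.

We have $X^\natural_K=X\times X''$. Here $X''(K)\ne\emptyset$, because $X^\natural(k(t))\neq\emptyset$ by [GHS]. Lift $x,x'$ to points $x^\natural,x'^\natural\in X^\natural(K)$.

Let $\mathcal X^\natural\to\mathbb P^1_k$ be a projective model of $X^\natural$. After blowing up a subscheme supported over $t=0$, the projection $X^\natural_K\to X$ extends to an $\mathcal O$-morphism $\mathcal X^\natural_{\mathcal O}\to\mathcal X$.

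**3.4.3** *A section which degenerates into the special fiber.* Let $\Omega$ be the algebraic closure of $k((\varepsilon))$. Pull $\mathcal X^\natural$ back to $\mathbb P^1_\Omega$ by
$$t=\frac{\varepsilon s}{(s-1)^m}.$$
This function vanishes at $s=0$ and at $s=\infty$. So $x^\natural$ and $x'^\natural$ give points over the completions of $\Omega(s)$ at these two places.

By 2.1 there is a morphism $\sigma:\mathbb P^1_\Omega\to\mathcal X^\natural$ over the $t$-line, such that $\sigma(0)$ and $\sigma(\infty)$ are the specializations of $x^\natural$ and $x'^\natural$. It is defined over $k((e))$, where $e^L=\varepsilon$ for some $L$.

On $\mathbb P^1_{k[[e]]}$, consider the chain formed by the section $s=0$, the special fiber, and the section $s=\infty$. Blow up nodes of this chain, and of its successive total transforms, until $\sigma$ is regular at every node. The process ends, by elimination of indeterminacy on regular surfaces.

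Let $\Gamma_1,\dots,\Gamma_l$ be the vertical components, ordered from $s=0$ to $s=\infty$. The valuation $v_j$ of $\Gamma_j$ is monomial in $e,s$, with $v_j(e)>0$, and it takes every integer value on Laurent monomials. The Laurent monomials of value zero are the powers of a single one, $s_j$. We choose $s_j$ so that it restricts to a coordinate on $\Gamma_j$ which is $0$ at the first node and $\infty$ at the second.

The formula for $t$ shows that $v_j(t)>0$. Thus $\sigma$ sends $\Gamma_j$ into the fiber $t=0$, and by composition we get $q_j:\Gamma_j\to Y$. Since $\sigma$ is regular at the nodes, $q_j(\infty)=q_{j+1}(0)$. For the same reason, $q_1(0)$ and $q_l(\infty)$ are the specializations of $x$ and $x'$.

**3.4.4** *The link condition.* Let $p$ be the image under $q_j$ of the generic point of $\Gamma_j$, and put $d=d(p)$. The completed valuation ring of $v_j$ is an $\mathcal O$-algebra, and $\sigma$ defines a point of $\mathcal X$ with values in it. Pulling back $t=u\theta^d$ gives
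$$e^Ls=u\,\theta_1^d,\qquad \theta_1=\theta\,(s-1)^{m/d}.$$
Choose a Laurent monomial $\chi$ with $v_j(\chi)=v_j(\theta_1)$. Then $e^Ls\chi^{-d}=s_j^\kappa$ for some integer $\kappa$. Comparing the exponents of $s$ shows that $\kappa$ is prime to $d$. Moreover $u=s_j^\kappa(\chi/\theta_1)^d$, so
$$q_j^*u(p)\in s_j^{\kappa}\cdot\bigl(k(s_j)^\times\bigr)^d.$$
Choose $\kappa'>0$ with $\kappa\kappa'\equiv1\pmod d$. After the substitution $s_j=s^{\kappa'}$, the map $q_j$ is a link with the same end points. ∎

## 4. Integral models of the line

The chain in 3.3 comes from a curve on which $t$ is not constant, so it does not yet give a curve in $X$. In this section I place the same links in the special fiber of a model of $\mathbb P^1_K$, and lift them over $\mathcal O$. Finitely many discs have to be removed in the process.

**4.1 Definition.** A *monomial* of $\overline K$ is an element $a=\lambda t^r$ with $\lambda\in k^\times$ and $r\in\mathbb Q$. I call $r$ its *exponent*. For a finite nonempty Galois stable set $\Sigma$ of monomials, put
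$$W_\Sigma=\mathbb P^1\setminus\bigcup_{a\in\Sigma}\{|z-a|<|a|\}.$$
The removed discs, or *holes*, are disjoint. So $W_\Sigma$ is a connected affinoid over $K$, and it contains $0$ and $\infty$. Let $\mathcal A_\Sigma$ be its ring of analytic functions.

**4.2 Proposition.** *There are a set $\Sigma$ as in 4.1, with all exponents positive, and a $K$-morphism $\varphi:\operatorname{Spec}\mathcal A_\Sigma\to X$, such that $\varphi(\infty)=x$ and $\varphi(0)=x'$.*

**4.3 Proof of 4.2.**

**4.3.1** *Equations on the target.* Take $P_j,q_j$ as in 3.3, and number the components of $Y$ so that $m_1=1$. Choose an affine open set $U\subset\mathcal X$ containing all the $P_j$, on which each $Y_i$ has an equation $y_i$. After multiplying $y_1$ by a unit,
$$t=\prod y_i^{m_i}.$$
Let $I_j$ and $d_j$ be the values of $I(p)$ and $d(p)$ at the generic point $p$ of the image of $q_j$. For $i\notin I_j$, put
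$$\alpha_{ji}=\operatorname{ord}_0q_j^*y_i,\qquad \beta_{ji}=\operatorname{ord}_\infty q_j^*y_i.$$
Thus $\alpha_{ji}>0$ exactly when $i\in I(P_{j-1})$, and $\beta_{ji}>0$ exactly when $i\in I(P_j)$.

In 3.2 we may take $u=\prod_{i\notin I_j}y_i^{m_i}$. The link condition then gives
$$\sum_{i\notin I_j}m_i\alpha_{ji}\equiv1,\qquad \sum_{i\notin I_j}m_i\beta_{ji}\equiv-1\pmod{d_j}.\tag{$*$}$$
In particular $d(P_j)=1$ for every $j$.

**4.3.2** *The model of the line.* Let $b_0$ be a large integer, to be specified in 4.3.3. Choose an open interval $\Delta\subset(1,2)$ containing no rational number with denominator less than $b_0$.

In $\Delta$ choose $r_1<\dots<r_l$, each having numerator $\equiv1$ and denominator $\equiv0$ modulo $m$ when written in lowest terms. Such fractions are dense, as one sees by taking powers of $m$ as denominators.

Let $\mathcal F$ be the set of fractions in $[1,2]$ with denominator at most $b_1$. For $b_1$ large, $\mathcal F$ contains the $r_j$, their neighbors in $\mathcal F$ lie in $\Delta$, and at least two members of $\mathcal F$ lie between $r_j$ and $r_{j+1}$.

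Consecutive members $c/b<c'/b'$ of $\mathcal F$ satisfy $c'b-cb'=1$. Therefore the left neighbor $r_j^-$ of $r_j$ has denominator $\equiv1$, and the right neighbor $r_j^+$ has denominator $\equiv-1$, modulo $m$.

Let $\overline T$ be the toric model of $\mathbb P^1_K$ over $\mathcal O$ defined by $\mathcal F$. It is regular and projective. Its special fiber is a chain of curves $D_r\cong\mathbb P^1_k$, for $r=c/b\in\mathcal F$, with
$$\operatorname{ord}_{D_r}t=b,\qquad \operatorname{ord}_{D_r}z=c.$$
The section $z=\infty$ meets $D_1$, and the section $z=0$ meets $D_2$. Let $\overline C$ be the reduced union of the $D_r$ and these two sections. Each $D_r$ contains two nodes of $\overline C$, namely the zero and the pole of its coordinate $z^b/t^c$.

**4.3.3** *Orders of vanishing.* To each $r=c/b\in\mathcal F$ we attach nonnegative integers $\nu_i(r)$ with
$$\sum_i m_i\nu_i(r)=b.$$
With the convention $r_0=-\infty$ and $r_{l+1}=+\infty$, we require:

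(i) $\nu_i(r_j)>0$ exactly for $i\in I_j$.

(ii) If $r_j<r<r_{j+1}$, then $\nu_i(r)>0$ exactly for $i\in I(P_j)$.

(iii) For $i\notin I_j$, we have $\nu_i(r_j^-)=\alpha_{ji}$ and $\nu_i(r_j^+)=\beta_{ji}$.

This is possible when $b_0$ is large in terms of the $m_i,\alpha_{ji},\beta_{ji}$. Indeed, for a nonempty set $I$, every large multiple of $\gcd\{m_i\mid i\in I\}$ is a combination of these $m_i$ with positive coefficients.

For (i), use that $d_j$ divides the denominator of $r_j$. For (iii), use $(*)$ and the congruences for the denominators of $r_j^\pm$. For the other $r\in\Delta$, use $d(P_j)=1$. If $r\notin\Delta$, the point concerned is $P_0$ or $P_l$. It lies on a single component, of multiplicity one, so no condition on $b$ is needed.

Choose an affine open set $T\subset\overline T$ containing all nodes of $\overline C$, on which $\sum_r\nu_i(r)D_r$ has an equation $g_i$. After multiplying $g_1$ by a unit,
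$$t=\prod g_i^{m_i}.$$

**4.3.4** *A smooth lifting problem.* Let $H\subset\mathbb G_m^\mu$ be the torus $\prod w_i^{m_i}=1$. Define
$$Z=\{y_i=w_ig_i\text{ for all }i\}\subset T\times_{\mathcal O}U\times_kH.$$
I claim that $Z\to T$ is smooth along $t=0$. It is a base change of
$$U\times_k H\longrightarrow\operatorname{Spec}\mathcal O[\xi_1,\dots,\xi_\mu]\big/\bigl(\textstyle\prod\xi_i^{m_i}-t\bigr),\qquad \xi_i=y_i/w_i.$$
Both schemes are regular. So it suffices to check that the differentials of the $y_i/w_i$ are independent in the cotangent space at each closed point $(p,w)$ over $t=0$.

For $i\in I(p)$ they are nonzero multiples of the $dy_i$, which are independent by the normal crossings condition. For $i\notin I(p)$, their components along $H$ are nonzero multiples of the $dw_i/w_i$. These are independent, because the only relation on $H$ is $\sum m_i\,dw_i/w_i=0$, and $I(p)\neq\emptyset$. This proves the claim.

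**4.3.5** *A section of $Z$ over $\overline C\cap T$.* We define it on one component at a time. It has to be regular at the nodes, with the same value on the two branches.

*The horizontal components.* Map the sections $z=\infty$ and $z=0$ to $U$ by $x$ and $x'$, and put $w_i=y_i/g_i$. These are units of $\mathcal O$ by (ii), and they satisfy the equation of $H$.

*The curves $D=D_{r_j}$.* Identify $D$ with $\mathbb P^1_k$ so that the left node is $0$ and the right node is $\infty$. Map $D$ to $Y$ by $q_j$. For $i\in I_j$, both sides of $y_i=w_ig_i$ vanish. For $i\notin I_j$, put
$$w_i=q_j^*y_i\big/(g_i|_D).$$
By (iii) these functions are units at both nodes. Hence so is $G=\prod_{i\notin I_j}w_i^{m_i}$.

The function $G$ is a $d_j$-th power. To see this, set $\theta=\prod_{i\in I_j}g_i^{m_i/d_j}$, and choose a Laurent monomial $\chi$ in $t,z$ with the same order along $D$. Then
$$\prod_{i\notin I_j}g_i^{m_i}=(t\chi^{-d_j})\,(\chi/\theta)^{d_j},$$
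and the first factor restricts to a power of the coordinate of $D$. Together with the link condition, this shows that the divisor of $G$ is divisible by $d_j$ away from the nodes. At the nodes it is zero. So $G=G_1^{d_j}$, with $G_1$ a unit at the nodes.

Write $d_j=\sum_{i\in I_j}e_im_i$ with $e_i\in\mathbb Z$, and put $w_i=G_1^{-e_i}$ for $i\in I_j$. The equation of $H$ now holds.

*The curves $D_r$ with $r_j<r<r_{j+1}$.* Map $D_r$ to the point $P_j$. For $i\notin I(P_j)$ we must put $w_i=y_i(P_j)/g_i$. These functions are units at the nodes, and their values there agree with those on the adjacent components.

The remaining $w_i$ are subject only to the equation of $H$, which prescribes $\prod_{i\in I(P_j)}w_i^{m_i}$. Since $d(P_j)=1$, this product is the first member of a basis of the Laurent monomials in the $w_i$, $i\in I(P_j)$. The other members of the basis can be chosen freely. We take for them rational functions with prescribed nonzero values at the two nodes. Treating these curves in turn, we can match all the values already chosen.

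Now shrink $T$, keeping it affine and keeping the nodes, so that all these data are regular on $C=\overline C\cap T$ and map into $U\times H$. Since $C$ is a normal crossings divisor, they glue to a section $C\to Z$.

**4.3.6** *Lifting.* Let $\widehat R$ be the $t$-adic completion of $\mathcal O(T)$, and let $\mathfrak c\subset\widehat R$ be the ideal of $C$. Some power of $\mathfrak c$ lies in $(t)$, so $\widehat R$ is $\mathfrak c$-adically complete.

By 4.3.4, the section over $C$ lifts to $\operatorname{Spec}\widehat R\to Z$. Projecting to $U$ gives an $\mathcal O$-morphism $\operatorname{Spec}\widehat R\to\mathcal X$ which restricts to $x$ and $x'$ on the two horizontal sections.

The ring $\widehat R[1/t]$ is the affinoid algebra of the set of points of $\mathbb P^1_K$ that specialize into $T$. The special fiber of $T$ omits finitely many points of that of $\overline T$. Each is given on some $D_{c/b}$ by an equation $z^b/t^c=\lambda\in k^\times$. The points specializing there form the discs $|z-a|<|a|$ with $a^b=\lambda t^c$. Therefore $\widehat R[1/t]=\mathcal A_\Sigma$, where all exponents of $\Sigma$ lie in $[1,2]$. ∎

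## 5. Filling the holes

Theorem 1.5 follows at once from 4.2 and the next statement.

**5.1 Proposition.** *Let $X$ be a smooth projective geometrically retract rational variety over $K$. Let $\Sigma$ be as in 4.1, with all exponents positive, and let $\varphi:\operatorname{Spec}\mathcal A_\Sigma\to X$ be a $K$-morphism. Then there is a $K$-morphism $f:\mathbb P^1_K\to X$ with $f(0)=\varphi(0)$ and $f(\infty)=\varphi(\infty)$.*

The proof is a second application of 2.2. The rings are introduced in 5.2 and 5.3, and 5.4 supplies the analogue of the map $\Phi$ in 2.3.3.

**5.2 Notation.** Write $\mathcal A=\mathcal A_\Sigma$. It is a Dedekind domain. Let $\mathcal A^\circ$ be its unit ball, and $\mathbb F$ its fraction field.

For $a\in\Sigma$ put $\zeta_a=(z-a)/a$, and define
$$\mathcal E_a=\Bigl\{\sum_{j\in\mathbb Z}c_j\zeta_a^j\ \Bigm|\ c_j\in K(a)\text{ bounded},\ c_j\to0\text{ as }j\to-\infty\Bigr\},$$
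with norm $\sup|c_j|$. If $K(a)=k((\varpi))$, this is the complete field $k((\zeta_a))((\varpi))$.

Let $\mathcal E_a^+=k[[\zeta_a,\varpi]][1/\varpi]$ be the subring of series without negative powers of $\zeta_a$. Its fraction field $\mathcal M_a$ is dense in $\mathcal E_a$.

Let $\mathcal E,\mathcal E^+,\mathcal M$ be the products of these rings, with $a$ running over representatives of the Galois orbits in $\Sigma$. Expansion in $\zeta_a$ gives embeddings $\mathbb F\subset\mathcal E_a$, which do not increase norms on $\mathcal A$. Let $\mathcal E^-\subset\mathcal E$ be the image of $\{f\in\mathcal A\mid f(\infty)=0\}$.

**5.3 Lemma.**

*5.3.1 On $\mathcal E^-$ the norms of $\mathcal A$ and $\mathcal E$ agree, and $\mathcal E=\mathcal E^-\oplus\mathcal E^+$.*

*5.3.2 An element of $\mathbb F$ whose image lies in $\mathcal M$ belongs to $K(z)$.*

*Proof.* We use the Mittag-Leffler decomposition ([FP], §2.2). Over a finite extension containing $\Sigma$, every analytic function on $W_\Sigma$ can be written uniquely as
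$$f=f(\infty)+\sum_{a\in\Sigma}\sum_{j\ge1}c_{a,j}\zeta_a^{-j},\qquad c_{a,j}\to0.$$
Its norm is the largest absolute value of a coefficient. The function is defined over $K$ exactly when this expression is Galois invariant.

For distinct monomials $a,a'$ we have $|a-a'|=\max(|a|,|a'|)$. Hence
$$\zeta_{a'}^{-1}=\frac{a'}{(a-a')+a\zeta_a}$$
is a power series in $\zeta_a$ with coefficients of absolute value at most one. So the negative part of $f$ in $\mathcal E_a$ is exactly $\sum_jc_{a,j}\zeta_a^{-j}$. These parts can be prescribed freely at one point of each orbit, and 5.3.1 follows.

Let $f$ be as in 5.3.2. By Weierstrass preparation, a nonzero element of $\mathcal E_a^+$ is a unit times a polynomial in $z$. Also, $f$ has finitely many poles on $W_\Sigma$. So there is a nonzero $P\in K[z]$ such that $Pf\in\mathcal E^+$, and $Pf$ has no pole on $W_\Sigma\setminus\{\infty\}$. For a suitable $P_1\in K[z]$, we then have $Pf-P_1\in\mathcal E^-\cap\mathcal E^+=0$. ∎

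Choose an affine open set $X_0\subset X$ containing $\varphi(0)$ and $\varphi(\infty)$, with an étale map $\eta:X_0\to\mathbb A^n_K$. Let $f_1,\dots,f_\tau$ generate its coordinate ring. We regard $\varphi$ as a point of $X_0(\mathbb F)$. The functions $f_i(\varphi)$ are regular at $0$ and $\infty$.

**5.4 Lemma.** *There are points $\Phi(h)\in X_0(\mathbb F)$, for $h\in(\mathcal A^\circ)^n$, with the following properties:*

*5.4.1 Each $f_i(\Phi(h))-f_i(\varphi)$ is given by a power series in $h$ whose coefficients lie in $\mathcal A^\circ$, tend to zero, and vanish at $0$ and $\infty$.*

*5.4.2 $\eta(\Phi(h))=\eta(\varphi)+\delta h$, for a fixed nonzero $\delta\in\mathcal A^\circ$.*

*5.4.3 For every nonempty open set $V\subset X$, there is $h_0\in\mathcal O^n$ with $\Phi(h_0)\in V(\mathbb F)$.*

*Proof.* Expand $w_i=f_i-f_i(\varphi)$ as formal power series over $\mathbb F$ in the variables $\eta-\eta(\varphi)$. We bound their denominators by Eisenstein's classical argument.

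Since $\eta$ is étale, these series solve a system of $\tau$ polynomial equations over $\mathcal A^\circ$ whose Jacobian determinant $\delta_0$ with respect to $w$, taken at the origin, is nonzero. Substitute
$$\eta-\eta(\varphi)=\delta_0^2h,\qquad w=\delta_0w'.$$
Multiply the system by the adjugate of the Jacobian matrix at the origin, and divide by $\delta_0^2$. It takes the form
$$w'=(\text{terms linear in }h)+(\text{terms of degree}\ge2\text{ in }h,w'),$$
with coefficients in $\mathcal A^\circ$. Therefore $w_i\in\mathcal A^\circ[[h]]$, with zero constant term.

Choose a nonzero $\vartheta\in\mathcal A^\circ$ vanishing at $0$ and $\infty$, and replace $h$ by $t\vartheta h$. The series now converge on $(\mathcal A^\circ)^n$, and their values satisfy the equations of $X_0$. This gives 5.4.1 and 5.4.2, with $\delta=t\vartheta\delta_0^2$.

For 5.4.3, take a nonzero regular function on $X_0$ which vanishes outside $V$. Its expansion in $h$ is nonzero, because $X_0$ is geometrically integral. View this expansion as a convergent series over one of the complete fields $\mathcal E_a$. By Strassmann's theorem, applied one variable at a time, it does not vanish on all of $\mathcal O^n$. ∎

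**5.5 Proof of 5.1.** Choose $N$ such that $\iota$ and $\rho$ are defined over $K_N$. We may assume that the domain of $\iota$ is $V_{K_N}$, for an open set $V\subset X$.

**5.5.1** *We may assume that $K(a)\supset K_N$ for all $a\in\Sigma$.* Let $N'$ be $N$ times the product of the numerators of the exponents of $\Sigma$. The map $z\mapsto z^{N'}$ fixes $0$ and $\infty$. Since $k$ has characteristic zero, the preimage of $W_\Sigma$ is $W_{\Sigma'}$, where $\Sigma'$ is the set of $N'$-th roots of the elements of $\Sigma$.

Every exponent of $\Sigma'$ has denominator divisible by $N$. So $K(a)\supset K_N$ for all $a\in\Sigma'$. Replace $\Sigma$ by $\Sigma'$, and $\varphi$ by its pullback. From now on, $\iota$ and $\rho$ are defined over each of the fields $\mathcal M_a$.

**5.5.2** *Coordinates at the holes.* Take $\Phi$ and $h_0$ from 5.4, and put $\varphi_0=\Phi(h_0)\in V(\mathbb F)$. By 5.4.1 and 5.4.2, the map $h'\mapsto\Phi(h_0+h')$ defines an analytic isomorphism from a neighborhood of $0$ in $\mathcal E_a^n$ to a neighborhood of $\varphi_0$ in $X(\mathcal E_a)$.

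Choose a linear map $\lambda:\mathbb A^M_k\to\mathbb A^{M-n}_k$ such that $\Theta=(\rho,\lambda)$ is étale at $\iota(\varphi_0)\in V'(\mathcal E_a)$ for each $a$. A general $\lambda$ has this property. The inverse function theorem over $\mathcal E_a$ gives a convergent power series
$$\Psi_a(h',h'')=\Theta^{-1}\bigl(\Phi(h_0+h'),\ \lambda\iota(\varphi_0)+h''\bigr)\in V'(\mathcal E_a)\subset\mathcal E_a^M,$$
with constant term $\iota(\varphi_0)$ and invertible linear term.

**5.5.3** *Gluing.* By 5.3.1 and the density of $\mathcal M$ in $\mathcal E$, lemma 2.2 applies to $\Psi=(\Psi_a)_a$. It gives a small $h=(h',h'')\in(\mathcal A^\circ)^M$ with $\Psi_a(h)\in V'(\mathcal M_a)$ for all $a$.

Put $f=\Phi(h_0+h')\in X_0(\mathbb F)$. Its image in $X_0(\mathcal E_a)$ is $\rho(\Psi_a(h))$, so its coordinates lie in $\mathcal M_a$ for every $a$. By 5.3.2, they lie in $K(z)$.

Since $X$ is projective, $f$ is a $K$-morphism $\mathbb P^1_K\to X$. By 5.4.1 it has the same values as $\varphi$ at $0$ and $\infty$. This proves 5.1, and with it theorem 1.5. ∎

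## References

[AF] A. Alarcón, F. Forstnerič, *Oka-1 manifolds*, arXiv:2303.15855.

[BW] O. Benoist, O. Wittenberg, *The tight approximation property*, J. reine angew. Math. 776 (2021).

[CT] J.-L. Colliot-Thélène, *Variétés presque rationnelles, leurs points rationnels et leurs dégénérescences*, in Arithmetic Geometry, Lecture Notes in Math. 2009, Springer; arXiv:0809.1386.

[CTSa] J.-L. Colliot-Thélène, J.-J. Sansuc, *La R-équivalence sur les tores*, Ann. Sci. École Norm. Sup. 10 (1977).

[CTSk] J.-L. Colliot-Thélène, A. N. Skorobogatov, *R-equivalence on conic bundles of degree 4*, Duke Math. J. 54 (1987).

[FFW] J. E. Fornæss, F. Forstnerič, E. F. Wold, *Holomorphic approximation: the legacy of Weierstrass, Runge, Oka–Weil, and Mergelyan*, in Advancements in Complex Analysis, Springer, 2020.

[FP] J. Fresnel, M. van der Put, *Rigid analytic geometry and its applications*, Birkhäuser, 2004.

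[GHS] T. Graber, J. Harris, J. Starr, *Families of rationally connected varieties*, J. Amer. Math. Soc. 16 (2003).

[Go] A. Gournay, *A Runge approximation theorem for pseudo-holomorphic maps*, Geom. Funct. Anal. 22 (2012).

[Gr] M. J. Greenberg, *Rational points in Henselian discrete valuation rings*, Publ. Math. IHÉS 31 (1966).

[HH] D. Harbater, J. Hartmann, *Patching over fields*, Israel J. Math. 176 (2010).

[HHK] D. Harbater, J. Hartmann, D. Krashen, *Applications of patching to quadratic forms and central simple algebras*, Invent. Math. 178 (2009).

[HT] B. Hassett, Y. Tschinkel, *Weak approximation over function fields*, Invent. Math. 163 (2006).

[IH] *The integral Hodge conjecture for one-cycles on rationally connected varieties*, arXiv:2612.11775.

[Ka] K. Kato, *Logarithmic structures of Fontaine–Illusie*, in Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press, 1989.

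[Ko] J. Kollár, *Specialization of zero cycles*, Publ. Res. Inst. Math. Sci. 40 (2004).

[Kr] D. Krashen, *Field patching, factorization, and local-global principles*, in Quadratic Forms, Linear Algebraic Groups, and Cohomology, Springer, 2010.

[Ma] D. Madore, *Équivalence rationnelle sur les hypersurfaces cubiques de mauvaise réduction*, J. Number Theory 128 (2008).

[Pi] A. Pirutka, *R-equivalence on low degree complete intersections*, J. Algebraic Geom. 21 (2012).

[RS] M. Roth, J. Starr, *Weak approximation and R-equivalence over function fields of curves*, arXiv:0908.0096.

[Si] Y.-T. Siu, *Every Stein subvariety admits a Stein neighborhood*, Invent. Math. 38 (1976).

[T1] Z. Tian, *R-equivalence on del Pezzo surfaces of degree 4 and cubic surfaces*, Taiwanese J. Math. 19 (2015).

[T2] Z. Tian, *Zero cycles on rationally connected varieties over Laurent fields*, arXiv:2010.04996.

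[TZ] Z. Tian, H. R. Zong, *Weak approximation for isotrivial families*, J. reine angew. Math. 752 (2019).
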